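\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\eps}{\varepsilon}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Enc}{\mathrm{Enc}}
\newcommand{\tgt}{\mathrm{tgt}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\DTIME}{\mathsf{DTIME}}

\title{A tight lower bound for preemptive job shops\\ with a constant number of machines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study makespan minimization in job shops with preemption. For a constant number $m$ of machines, Bansal, Kimbrel, and Sviridenko gave a $(2+\eps)$-approximation [SODA 2005, MOR 2006]. Mastrolilli and Svensson ruled out a PTAS for $m\ge3$, unless NP has quasi-polynomial time algorithms [FOCS 2008, JACM 2011]. This left open whether the factor $2$ can be beaten, and whether there is a PTAS for $m=2$. Even for unbounded $m$, the best known lower bound was $5/4$.

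In this paper we answer both questions negatively. Unless $\NP\subseteq\DTIME(n^{O(\log^*n)})$, for every $\eps>0$ there is a constant $m$ for which no $(2-\eps)$-approximation exists, and there is no PTAS on two machines. If $m$ may grow like an iterated logarithm of $n$, then a $(2-\eps)$-approximation is NP-hard. All results hold for operations of unit length. Our main tool resembles a step in the QPTAS of Das and Wiese for scheduling with precedence constraints: a chain that is cut at the boundaries of a laminar family of intervals can be pushed down the family, level by level, at a small loss.
\end{abstract}

\section{Introduction}

The job shop is one of the oldest models in scheduling theory, and its approximability appears in the list of ten open problems by Schuurman and Woeginger~\cite{SchW}. We are given $m$ machines and a set of jobs. Each job is a sequence of operations, and each operation has a length and a prescribed machine. A job may use a machine many times, also in consecutive operations. A machine processes one operation at a time, and an operation can start only when the previous operation of its job has completed. We want to minimize the makespan. In the preemptive problem $J|pmtn|C_{\max}$, an operation may be interrupted and resumed later. We denote by $n$ the total number of operations.

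Bansal, Kimbrel, and Sviridenko~\cite{BKS} gave an $O(\log m/\log\log m)$-approximation for this problem. To our knowledge, the best lower bound is still the factor $5/4$ of Williamson et al.~\cite{WHH}, which needs an unbounded number of machines. Recently, Guruswami, Ren, and Tang~\cite{GRT} ruled out every constant factor for unit operations with arbitrary precedence constraints. Their instances do not consist of chains, so they are not job shops.

A shop often has few machines, and hence the case of constant $m$ has received much attention. There is a PTAS if the number of operations per job is also constant~\cite{JSS}. Without this restriction, the best ratio that holds for all constant $m$ is $2+\eps$~\cite{BKS}. For $m=2$, the ratio $3/2$~\cite{SevW,AJK} was improved to $1.45$~\cite{BKS}. The factor $2$ arises from treating long and short jobs separately. There are few long jobs, so dynamic programming applies to them, and the short jobs alone can be scheduled almost within the maximum machine load. To do better, an algorithm must overlap the two groups.

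Mastrolilli and Svensson~\cite{MS} showed that this cannot be done perfectly. Using jobs that alternate between machines at very different frequencies, they ruled out a PTAS for two machines without preemption and for three machines with preemption, unless NP has quasi-polynomial time algorithms. For preemptive schedules, this leaves the case $m=2$ open, and for larger constant $m$ it leaves a gap between a constant close to $1$ and $2$.

The situation is different for unit jobs with precedence constraints on a constant number of \emph{identical} machines. Following Levey and Rothvoss~\cite{LR}, Das and Wiese~\cite{DW} gave a simple QPTAS for that problem, and exact algorithms have been announced since~\cite{OpenAI,Jansen}. Das and Wiese examine the optimal schedule through a laminar family of intervals in which each interval has many children. For a long chain, they single out its first and its last job in each child. Every other job of the chain is then confined to one child, i.e., it is pushed down one level. The jobs that are singled out are few, and the losses on all levels add up to only a small amount.

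\subsection{Our Contribution}

We show that the factor $2$ is the right answer for preemptive job shops with a constant number of machines. Unless $\NP\subseteq\DTIME(n^{O(\log^*n)})$, for every $\eps>0$ there is an $m$ such that $Jm|pmtn|C_{\max}$ has no polynomial time $(2-\eps)$-approximation (Theorem~\ref{thm:main}). Under the same assumption, $J2|pmtn|C_{\max}$ has no PTAS (Theorem~\ref{thm:two}). Under the Exponential Time Hypothesis (ETH)~\cite{IP}, both results extend to time $2^{n^{c/\log^*n}}$ for some $c>0$, so there is not even a QPTAS. Under $\mathsf{P}\ne\NP$ alone, we raise the lower bound for $J|pmtn|C_{\max}$ from $5/4$ to $2-\eps$, even if $m$ is at most any fixed iterated logarithm of $n$ (Theorem~\ref{thm:np}). We do not obtain NP-hardness for constant $m$, and we do not determine the best ratio for an individual value such as $m=2$.

Our instances have a constant number of long jobs, which we call \emph{clocks}, and many short jobs. Each piece of a short job has a few intended positions on each clock. If it runs at any other position, then it needs the machine that this clock is waiting for, and so it delays the clock. The lag between the clocks encodes a solution of a label cover instance. If there is a perfect solution, then all short jobs fit next to the clocks. Otherwise, almost no piece is at an intended position of two clocks at once. Then some clock is delayed by nearly all pieces, which doubles the makespan.

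The difficulty is that a constant number of machines must tell polynomially many positions apart. We replace the name of each position by many repetitions of a codeword over an exponentially smaller alphabet, and we iterate this $O(\log^*n)$ times. A schedule might try to cheat by spreading a codeword over many positions of a clock. Here our argument resembles that of Das and Wiese, with the opposite purpose. The progress of a clock defines a laminar family of intervals. On each level we discard from each short job the last codeword in each interval. All other codewords are pushed down into single intervals, where the distance of the code prevents cheating. The losses decay geometrically over the levels.

Two further ingredients have precedents. Periodic jobs on separated time scales are the basis of~\cite{MS}. Replacing letters by codewords is the usual way to shrink an alphabet, see~\cite{BDGK} for the case of edit distance.

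\section{Reduction}\label{sec:reduction}

We write $[x]:=\{1,\dots,x\}$, and logarithms have base $2$. All our operations have length $1$. A preemptive schedule processes each of them during a finite union of intervals of the form $[t,t')$ with real endpoints. We prove all lower bounds on the makespan for such schedules, while the schedules that we construct use no preemption. Hence our results also apply to the non-preemptive problem with unit operations.

A \emph{label cover} instance consists of a bipartite graph $(U,V,E)$ and a map $\pi_{uv}:[a]\to[b]$ for each edge $uv$. All vertices in $U$ have the same degree $d$, and all vertices in $V$ have the same degree $d'$. A labeling $\sigma$ maps $U$ to $[a]$ and $V$ to $[b]$. It \emph{satisfies} $uv$ if $\pi_{uv}(\sigma(u))=\sigma(v)$. We denote by $V_u$ the set of neighbors of $u\in U$.

\begin{proposition}[\cite{ALMSS,AS,Raz}, see \cite{Feige} for the regularity]\label{prop:lc}
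For every $s>0$ there are $a,b\in\N$ and a polynomial time reduction from 3SAT to label cover with the following property. If the formula is satisfiable, then some labeling satisfies all edges. Otherwise, every labeling satisfies at most $s|E|$ edges.
\end{proposition}

Let $0<\eps<1$ and fix $\eta<\eps/8$ with $1/\eta\in\N$. We apply Proposition~\ref{prop:lc} with $s:=\eta^2/6$ and define
\[
K:=1/\eta,\qquad H:=a^2/s,\qquad P:=aH/\eta,\qquad G:=P+aH,\qquad \Lambda:=Kb/\eta .
\]
These are integers that depend only on $\eps$. Note that $H$ divides $G$, that $G=(1+\eta)P$, and that $\Lambda+Kb=(1+\eta)\Lambda$. There will be $K$ clocks.

\paragraph{Positions and patterns.}
Fix an order of $V$. A \emph{stretch} is a triple $(\lambda,h,v)\in[G]\times[H]\times V$, and we call $\lambda$ its \emph{layer}. It contains the \emph{positions} $(\lambda,h,v,i)$ with $i\in[\Lambda+Kb]$. Let $\Sigma$ be the set of all positions, ordered lexicographically. Let $X$ be the word that lists the positions in this order and repeats each of them $J:=d'H^{G-1}$ times.

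For each $u\in U$ and each vector $w\in[H]^G$ there is a \emph{pattern} $y=(u,w)$. It is the sequence of the \emph{parts} $(p,v,i)\in[P]\times V_u\times[\Lambda]$ in lexicographic order. For each $k\in[K]$ and each \emph{option} $o\in[a]$, such a part has the \emph{target}
\[
\tgt(k,o):=\bigl(p+oH,\ w_{p+oH},\ v,\ i+k\,\pi_{uv}(o)\bigr)\in\Sigma .
\]
The \emph{$k$-th set} of the part is $\{\tgt(k,o):o\in[a]\}$. Let $y_k$ be the word formed by the $k$-th sets of the parts of $y$. The intuition is that all parts of $(u,w)$ use the option $\sigma(u)$, and that in a stretch of $v$, clock $k$ runs $k\sigma(v)$ positions ahead. The length $L$ of $X$ and the total number $Y$ of parts in all patterns are
\begin{equation}\label{eq:LY}
L=G(\Lambda+Kb)H^G|E|,\qquad Y=P\Lambda H^G|E|=L/(1+\eta)^2 .
\end{equation}

\paragraph{Encoding.}
Next we shrink the alphabet. The following procedure applies to any word $X$ of length $L\ge|\Sigma|$ over an alphabet $\Sigma$, together with non-empty words whose letters are subsets of $\Sigma$ of size at most $\Delta$. For now $\Delta=a$.

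Let $r^*:=\max\{64,2(\Delta+1)/\eta\}$ and $\Sigma_0:=\Sigma$. For $\ell=0,1,\dots$ let $r_\ell:=\lceil\log|\Sigma_\ell|\rceil$, and stop if $r_\ell\le r^*$. Otherwise, choose a prime $q_\ell\in[r_\ell^2,2r_\ell^2]$ and assign to the letters $c\in\Sigma_\ell$ distinct polynomials $f_c$ over $\mathbb F_{q_\ell}$ of degree less than $r_\ell$. Let $\Sigma_{\ell+1}:=\mathbb F_{q_\ell}^2$. For $x\in\mathbb F_{q_\ell}$ and $S\subseteq\Sigma_\ell$ define $\varphi_x(c):=(x,f_c(x))$ and $\varphi_x(S):=\{\varphi_x(c):c\in S\}$. We replace each letter $c$ and each set $S$ by $R_\ell:=Lr_\ell$ copies of its \emph{codeword}
\[
\varphi_0(c)\,\varphi_1(c)\cdots\varphi_{q_\ell-1}(c)\qquad\text{or}\qquad\varphi_0(S)\,\varphi_1(S)\cdots\varphi_{q_\ell-1}(S),
\]
respectively. The sets still have size at most $\Delta$.

Let $D$ be the number of steps, and let $\Enc(\cdot)$ denote the result of all of them. Each letter turns into a word of length $B:=\prod_{\ell<D}q_\ell R_\ell$, and by induction
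\begin{equation}\label{eq:enc}
c\in S\quad\Longrightarrow\quad\Enc(c)_j\in\Enc(S)_j\quad\text{for all }j\in[B].
\end{equation}
We add unused letters to $\Sigma_D$ to obtain an alphabet $\Gamma$ of size exactly $A:=2^{r^*}$.

\paragraph{Machines and jobs.}
The machines are the pairs in $[K]\times(\Gamma\cup\{\bot\})$. Their number $m=K(A+1)$ depends only on $\eps$, and we also number them modulo $m$. Let $\rho:=L/\eta$.
\begin{itemize}
\item For each $k\in[K]$ there is a job called \emph{clock $k$}. For each letter $\gamma$ of $\Enc(X)$ in order, it has $m\rho$ operations on machine $(k,\gamma)$.
\item For each pattern $y$ and each $\nu\in[m]$ there is a \emph{short job} $(y,\nu)$. For each index $j$ of the equally long words $\Enc(y_1),\dots,\Enc(y_K)$ in order, it has $\rho$ \emph{rounds}. Each of these rounds has one operation on each of the machines $\nu,\nu+1,\dots,\nu+m-1$ in this order, except that it skips every machine $(k,\gamma)$ with $\gamma\in\Enc(y_k)_j$.
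\end{itemize}
Let $\tau:=m\rho B$ and $T:=\tau L$. Each letter of $X$ yields $\tau$ operations of each clock, so each clock has length $T$. Each part yields $\rho B$ rounds in each of $m$ jobs, so there are $\tau Y$ rounds in total.

\section{Analysis}\label{sec:analysis}

We first bound the running time of the reduction. Let $N$ be the number of clauses of the given formula.

\begin{lemma}\label{lem:size}
We have $\sum_{\ell<D}1/r_\ell\le2/r^*$ and $B=L^{O(\log^*L)}$. The reduction runs in time $N^{O(\log^*N)}$.
\end{lemma}
\begin{proof}
For $\ell<D$ we have $|\Sigma_{\ell+1}|\le4r_\ell^4$ and $r_\ell>64$. Hence $r_{\ell+1}\le3+4\log r_\ell\le r_\ell/2$. Since $r_{D-1}>r^*$, the first claim follows from a geometric series. Also, $r_{\ell+2}\le\log r_\ell$ as long as $r_\ell$ exceeds an absolute constant, so $D=O(\log^*L)$. Thus $B\le(2r_0^3L)^D=L^{O(\log^*L)}$. Finally, $L=O(|E|)$ is polynomial in $N$, and the instance has at most $(K+m)T$ operations.
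\end{proof}

Satisfiable formulas lead to short schedules.

\begin{lemma}\label{lem:yes}
If a labeling $\sigma$ satisfies all edges, then there is a schedule with makespan at most $(1+\eta)T$.
\end{lemma}
\begin{proof}
We build the schedule from \emph{steps} of length $\tau$. In one step, each clock can process one letter of $X$, since different clocks use different machines. Suppose that each clock $k$ processes a letter $c_k$ from the $k$-th set of the next part of some pattern $y$. Then the $m$ jobs of $y$ can process this part in the same step. To see this, split the step into $B$ phases of $m\rho$ time slots. In phase $j$, clock $k$ runs on machine $(k,\Enc(c_k)_j)$. In slot $t=0,\dots,m\rho-1$ of the phase, job $(y,\nu)$ runs on machine $\nu+t$, or waits if its round skips this machine. The short jobs use distinct machines, and by~\eqref{eq:enc} they skip the machines of the clocks.

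We go through the stretches $(\lambda,h,v)$ in order and do the following.
\begin{enumerate}
\item Each clock $k$ processes all copies of the first $k\sigma(v)$ positions of the stretch. This takes at most $KbJ$ steps.
\item For $i=1,\dots,\Lambda$ we use $J$ steps in which each clock $k$ processes the copies of the position $(\lambda,h,v,i+k\sigma(v))$. There are exactly $J$ patterns $(u,w)$ with $v\in V_u$ and $w_\lambda=h$, and we give one of these steps to each. If $p:=\lambda-\sigma(u)H$ lies in $[P]$, the pattern processes its part $(p,v,i)$ in this step. This is possible because $\pi_{uv}(\sigma(u))=\sigma(v)$, so that clock $k$ is at $\tgt(k,\sigma(u))$.
\item The clocks finish the stretch in at most $KbJ$ further steps.
\end{enumerate}
Each pattern processes all of its parts in the correct order. The number of steps is at most $L(\Lambda+2Kb)/(\Lambda+Kb)\le(1+\eta)L$.
\end{proof}

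For the converse, we fix an arbitrary preemptive schedule.

\subsection{Laminar family of intervals}\label{sec:laminar}

Fix a clock. Let $z(t)$ be the index of the first letter of $\Enc(X)$ whose operations in this clock are not all completed by time $t$. We set $z(t):=BL+1$ if the clock has completed. The function $z$ is non-decreasing.

Let $X^\ell$ be the word obtained from $X$ after $\ell$ steps of the encoding. Each letter of $X^\ell$ generates a block of consecutive letters of $\Enc(X)$. The times $t$ for which $z(t)$ lies in this block form an \emph{interval of level $\ell$}, and we say that this interval \emph{carries} the letter. These intervals form a laminar family with levels $0,\dots,D$. For $\ell<D$, an interval of level $\ell$ that carries $c$ has $q_\ell R_\ell$ children, and each of them carries a letter of the form $\varphi_x(c)$. On each level we add a \emph{final} interval, which starts when the clock completes and carries no letter.

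Now consider a short job. It consists of $\rho$ rounds for each letter of $\Enc(\bar y)$, where $\bar y$ is a word of sets. For clock $k$ and the job $(y,\nu)$, we take $\bar y=y_k$. Let $\bar y^\ell$ be the word obtained from $\bar y$ after $\ell$ steps, so that each round descends from one set in $\bar y^\ell$. A round is \emph{$\ell$-matched} if it starts in an interval of level $\ell$ that carries an element of this set. The next lemma is our version of pushing a chain down the levels.

\begin{lemma}\label{lem:push}
At most an $\eta$-fraction of the rounds of a short job are $D$-matched but not $0$-matched.
\end{lemma}
\begin{proof}
Each such round is $(\ell+1)$-matched but not $\ell$-matched for some $\ell<D$. We show that for each $\ell$, this holds for at most a $(\Delta+1)/r_\ell$-fraction of the rounds. The claim then follows from Lemma~\ref{lem:size} and the choice of $r^*$.

The word $\bar y^{\ell+1}$ consists of $|\bar y^\ell|R_\ell$ codewords. The rounds that descend from one codeword form a \emph{segment}. The segments have equal size, and they form a chain. For each non-final interval of level $\ell$ in which some round of the job starts, we discard the segment with the last such round. The fraction of discarded segments is at most
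\[
\frac{|X^\ell|}{|\bar y^\ell|R_\ell}=\frac{L}{|\bar y|\,Lr_\ell}\le\frac1{r_\ell}.
\]

Consider a remaining segment, and let $S$ be the set in $\bar y^\ell$ from which it descends. All its rounds start in the same interval of level $\ell$. If this interval is final, then none of them is $(\ell+1)$-matched. Otherwise, it carries a letter $c$. If $c\in S$, then all of them are $\ell$-matched.

So assume that $c\notin S$. A round that descends from $\varphi_x(S)$ is $(\ell+1)$-matched only if $\varphi_{x'}(c)\in\varphi_x(S)$ for some $x'$. This forces $x'=x$ and $f_c(x)=f_{c'}(x)$ for some $c'\in S$. Two distinct polynomials of degree less than $r_\ell$ agree on fewer than $r_\ell$ points. Hence at most $\Delta r_\ell$ of the $q_\ell\ge r_\ell^2$ values $x$ qualify. They account for at most a $\Delta/r_\ell$-fraction of the segment.
\end{proof}

\subsection{Free, aligned, and cut rounds}\label{sec:rounds}

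With respect to a given clock, we call a round \emph{free} if it is $D$-matched and \emph{aligned} if it is $0$-matched. We call it \emph{cut} if $z$ is not constant on the half-open interval from its start to its completion. The function $z$ increases $BL$ times, and the rounds of one job occupy disjoint intervals. Hence each short job has at most $BL$ cut rounds.

Let $F_k$ be the total number of rounds that are aligned with clock $k$. Almost all other rounds delay this clock.

\begin{lemma}\label{lem:delay}
For each $k\in[K]$, the makespan is at least $T+(1-2\eta)\tau Y-F_k$.
\end{lemma}
\begin{proof}
Each short job has at least $\rho B=BL/\eta$ rounds, so at most an $\eta$-fraction of them are cut. By Lemma~\ref{lem:push}, at most $F_k+\eta\tau Y$ rounds are free. Thus at least $(1-2\eta)\tau Y-F_k$ rounds are neither cut nor free.

Define the \emph{current machine} at time $t$ to be $(k,\Enc(X)_{z(t)})$ if $z(t)\le BL$, and $(k,\bot)$ otherwise. Clock $k$ can run only on the current machine. During a round that is neither cut nor free, the current machine does not change, and the round does not skip it. So the round occupies the current machine for one unit of time. These sets of times are disjoint for different rounds, and clock $k$ does not run during any of them.
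\end{proof}

\subsection{Few aligned rounds}

From now on we assume that every labeling satisfies at most $s|E|$ edges. It remains to find a clock $k$ for which $F_k$ is small. We derive this from the following statement about pairs of clocks.

\begin{lemma}\label{lem:pair}
For any two clocks $k<k'$, at most $12s\tau Y$ rounds are aligned with both.
\end{lemma}

To prove Lemma~\ref{lem:pair}, fix $k<k'$ and $\nu\in[m]$. Each time $t$ at which neither clock has completed defines a \emph{point} in $\Sigma\times\Sigma$, namely the letters carried by the two intervals of level $0$ that contain $t$. Let $Z$ be the set of all these points. Since $X$ is sorted, both coordinates are non-decreasing in $t$. So $Z$ is a chain in the product order. We will use that a chain in $[x]\times[x]$ has fewer than $2x$ elements.

A part of a pattern $y$ is \emph{collected} if one of its rounds in the job $(y,\nu)$ is aligned with both clocks. Fix one such round for each collected part. The point at its start time is $(\tgt(k,o),\tgt(k',o'))\in Z$ for some options $o,o'$. We call the part \emph{crossed} if $o\ne o'$, and \emph{straight} otherwise. The vectors $w$ make crossed parts rare.

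\begin{lemma}\label{lem:crossed}
There are at most $2sY$ crossed parts.
\end{lemma}
\begin{proof}
For layers $\lambda\neq\lambda'$, let $Z_{\lambda,\lambda'}$ be the set of all pairs $(h,h')$ such that $Z$ contains a point of the form $((\lambda,h,\cdot,\cdot),(\lambda',h',\cdot,\cdot))$. This set is a chain in $[H]\times[H]$, so it has fewer than $2H$ elements. Fix $u$ and $(p,v,i)$. The part $(p,v,i)$ of the pattern $(u,w)$ can be crossed only if $(w_{p+oH},w_{p+o'H})\in Z_{p+oH,\,p+o'H}$ for some $o\ne o'$. The fraction of vectors $w$ with this property is at most $a^2\cdot2H/H^2=2s$.
\end{proof}

To bound the number of straight parts, we read off a fractional labeling from $Z$. For a stretch $(\lambda,h,v)$ and a label $\beta\in[b]$, let $\mu_{\lambda,h,v}(\beta)$ be the fraction of all $i\in[\Lambda]$ for which
\[
\bigl((\lambda,h,v,i+k\beta),\ (\lambda,h,v,i+k'\beta)\bigr)\in Z .
\]
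For $u\in U$ we define
\[
\val(u,\lambda,h):=\max_{o\in[a]}\sum_{v\in V_u}\mu_{\lambda,h,v}(\pi_{uv}(o)).
\]

\begin{lemma}\label{lem:val}
For all $\lambda$ and $h$ we have $\sum_{u\in U}\val(u,\lambda,h)\le4s|E|$.
\end{lemma}
\begin{proof}
Since $k\ne k'$, different pairs $(i,\beta)$ yield different points. The chain $Z$ has fewer than $2(\Lambda+Kb)\le4\Lambda$ points with both coordinates in a given stretch. Hence $\sum_\beta\mu_{\lambda,h,v}(\beta)\le4$. So we can label each $v\in V$ at random such that it gets each label $\beta$ with probability at least $\mu_{\lambda,h,v}(\beta)/4$. Label each $u\in U$ with an option that attains the maximum above. In expectation, at least $\frac14\sum_u\val(u,\lambda,h)$ edges are satisfied, and this is at most $s|E|$.
\end{proof}

A short job might change its option from one part to the next. The shift by $oH$ layers ensures that it does this only rarely.

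\begin{lemma}\label{lem:straight}
There are at most $10sY$ straight parts.
\end{lemma}
\begin{proof}
Fix a pattern $(u,w)$. We say that a straight part $(p,v,i)$ with option $o$ \emph{lies in} the layer $\lambda=p+oH$. The values $\lambda$ and $o$ determine $p$. Hence the number of straight parts with a given layer $\lambda$ and a given option is at most $\Lambda\val(u,\lambda,w_\lambda)$, and it is also at most $\Lambda d$. Call a layer \emph{mixed} if it contains straight parts with different options.

Partition the layers into $G/H$ groups of $H$ consecutive layers. List the straight parts that lie in one group, in the order of the pattern. Along this list $p$ is non-decreasing. So is $\lambda$, since the chosen rounds start in this order. For two consecutive entries with values $(p,\lambda,o)$ and $(p',\lambda',o')$ we obtain
\[
o'H=\lambda'-p'\le\lambda+H-1-p=oH+H-1,
\]
and thus $o'\le o$. So the option changes fewer than $a$ times along the list. The parts in one layer are consecutive in the list, and therefore the group has fewer than $a$ mixed layers. Each of them contains at most $a\Lambda d$ straight parts.

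It follows that the pattern has at most
\[
\Lambda\sum_{\lambda\in[G]}\val(u,\lambda,w_\lambda)+\frac GH\,a^2\Lambda d
\]
straight parts. We sum over all $u$ and $w$, and we use Lemma~\ref{lem:val}, $a^2/H=s$, and $d|U|=|E|$. By~\eqref{eq:LY}, the total is at most $5sG\Lambda H^G|E|=5s(1+\eta)Y\le10sY$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pair}]
By Lemmas~\ref{lem:crossed} and~\ref{lem:straight}, for each $\nu\in[m]$ at most $12sY$ parts are collected. Each of them has $\rho B$ rounds in its job, and $m\rho B=\tau$.
\end{proof}

\begin{lemma}\label{lem:no}
If every labeling satisfies at most $s|E|$ edges, then every preemptive schedule has makespan at least $(2-6\eta)T$.
\end{lemma}
\begin{proof}
A round that is aligned with exactly $j$ clocks contributes $j\le1+\binom j2$ to $\sum_kF_k$. So Lemma~\ref{lem:pair} gives
\[
\sum_{k\in[K]}F_k\le\tau Y+\frac{K^2}2\cdot12s\tau Y=2\tau Y .
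\]
Hence $F_k\le2\eta\tau Y$ for some $k$. By~\eqref{eq:LY} we have $\tau Y\ge(1-2\eta)T$. Lemma~\ref{lem:delay} now shows that the makespan is at least $T+(1-4\eta)(1-2\eta)T\ge(2-6\eta)T$.
\end{proof}

Lemmas~\ref{lem:size}, \ref{lem:yes}, and~\ref{lem:no} together yield our main result.

\begin{theorem}\label{thm:main}
For every $\eps>0$ there are $m\in\N$ and $c>0$ such that $Jm|pmtn|C_{\max}$, even with unit operations, has no $(2-\eps)$-approximation algorithm that runs
\begin{itemize}
\item in polynomial time, unless $\NP\subseteq\DTIME(n^{O(\log^*n)})$, or
\item in time $O(2^{n^{c/\log^*n}})$, unless ETH fails.
\end{itemize}
\end{theorem}
\begin{proof}
Since $(2-\eps)(1+\eta)<2-6\eta$, such an algorithm decides whether the formula is satisfiable. This gives the first claim. For the second, let $\kappa\ge1$ be a constant with $n\le N^{\kappa\log^*N}$, and let $c:=1/(4\kappa)$. Then $n^{c/\log^*n}\le N^{1/4}$, both if $n\ge N$ and if $n<N$. We may assume that $N$ is at most cubic in the number of variables, so we would solve 3SAT in time subexponential in that number.
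\end{proof}

The reduction is deterministic, so it also excludes randomized algorithms under the randomized versions of these assumptions. Thus the ratio $2+\eps$ of~\cite{BKS} is tight. Stopping the encoding early gives a polynomial time reduction. Let $\log^{(g)}$ denote the $g$-fold iterated logarithm.

\begin{theorem}\label{thm:np}
For every $\eps>0$ and $g\in\N$, it is NP-hard to approximate $J|pmtn|C_{\max}$ within a factor of $2-\eps$, even with unit operations and $m\le\log^{(g)}n$.
\end{theorem}
\begin{proof}
Stop the encoding after at most $g+1$ steps, and let $\Gamma:=\Sigma_D$ and $m:=K(|\Gamma|+1)$. The bound on $\sum_{\ell<D}1/r_\ell$ and the proofs of Lemmas~\ref{lem:yes} to~\ref{lem:no} are unchanged. Now $B$ is polynomial in $L$, and $m=O((\log^{(g+1)}L)^4)$. Since $n\ge L$, we have $m\le\log^{(g)}n$ once $L$ exceeds a constant. Smaller label cover instances are solved by brute force.
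\end{proof}

\section{Two machines}

On two machines we use a single clock, and the short jobs must fill its idle slots almost exactly. We keep the encoding and Lemma~\ref{lem:push}, but we choose the words and the rounds differently.

By the PCP theorem~\cite{ALMSS,AS}, there is a constant $\theta>0$ and a polynomial time reduction from 3SAT to formulas with $M$ clauses of size at most $3$ that are either satisfiable or have at least $\theta M$ false clauses under every assignment. We may assume that each clause is \emph{positive} or \emph{negative}, i.e., its literals are all unnegated or all negated. Indeed, we can replace a clause $C^+\vee C^-$ with literals of both kinds by $C^+\vee x$ and $\neg x\vee C^-$ for a new variable $x$. This at most halves $\theta$. We denote by $|C|$ the number of variables in a clause $C$.

Let $\Sigma$ be the set of clauses, in a fixed order. Let $X:=X_1X_2X_3X_4$, where each $X_i$ lists clauses in this order:
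\begin{itemize}
\item $X_1$ repeats each positive clause $C$ exactly $|C|-1$ times, and $X_3$ does so $|C|$ times;
\item $X_2$ repeats each negative clause $C$ exactly $|C|$ times, and $X_4$ does so $|C|-1$ times.
\end{itemize}
For each variable that occurs in the formula, there is a word that lists first the positive and then the negative clauses containing it, again in this order. For each clause $C$ there are also $|C|-1$ \emph{filler} words, each consisting of the single letter $C$. So $C$ occurs $2|C|-1$ times in $X$, and equally often in all other words together. In particular, $L:=|X|\le5M$.

We regard the letters of these other words as singleton sets. We apply the encoding with $\Delta=1$ and some $\eta\le\theta/10$ with $1/\eta\in\N$, and we identify $\Gamma$ with $[A]$. Fix a constant $\delta<\theta/(90A^2)$ with $1/\delta\in\N$, and let $\rho:=L/\delta$.

Each variable or filler word $\bar y$ yields a short job with $\rho$ rounds for each letter $\alpha$ of $\Enc(\bar y)$. Such a round consists of $\alpha$ operations on machine $1$, followed by $A-\alpha$ operations on machine $2$. The clock is obtained from $X$ in the same way, with the two machines exchanged. The short jobs have $Q:=\rho BL$ rounds in total, and the clock has length $T:=AQ$. The definitions of free, aligned, and cut rounds carry over, and so does Lemma~\ref{lem:push}, whose proof does not depend on the content of a round.

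\begin{lemma}\label{lem:yes2}
If the formula is satisfiable, then there is a schedule with makespan $T$.
\end{lemma}
\begin{proof}
Fix a satisfying assignment. We embed the word of each true variable into $X_3X_4$, and the word of each false variable into $X_1X_2$. A positive clause $C$ has at most $|C|-1$ false variables, and a negative one has at most $|C|-1$ true variables. So we can use each occurrence of a letter in $X$ at most once. The fillers take the remaining occurrences.

Now run the clock without interruption. While it processes a letter of $X$, process the corresponding letter of the word embedded there. In each time slot, the two jobs use different machines.
\end{proof}

For the converse, fix a preemptive schedule with makespan at most $(1+\delta)T$. For $j\in[BL+1]$, let $I_j$ be the set of times $t$ before the end of the schedule with $z(t)=j$. Let $e_j$ be the amount of time in $I_j$ during which the clock does not run. Then $\sum_je_j\le\delta T=\delta AQ$.

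Let $\Omega_j$ be the set of rounds that start in $I_j$ and are not cut. They are processed entirely within $I_j$. Let $\alpha_\omega\in[A]$ be the letter of a round $\omega$, and let $\beta_j:=\Enc(X)_j$. For $j\le BL$, the capacities of the two machines during $I_j$ give
\begin{equation}\label{eq:cap}
\sum_{\omega\in\Omega_j}\alpha_\omega\le\beta_j\rho+e_j,\qquad\sum_{\omega\in\Omega_j}(A-\alpha_\omega)\le(A-\beta_j)\rho+e_j .
\end{equation}
In particular, $|\Omega_j|\le\rho+2e_j/A$.

\begin{lemma}\label{lem:free2}
At most $7A^2\delta Q$ rounds are cut or not free.
\end{lemma}
\begin{proof}
There are at most $L$ short jobs, so at most $BL^2=\delta Q$ rounds are cut. Also, $|\Omega_{BL+1}|\le2e_{BL+1}/A\le2\delta Q$. So at most $3\delta Q$ rounds lie outside $\Omega:=\bigcup_{j\le BL}\Omega_j$.

We add the two inequalities in~\eqref{eq:cap} with weights $(A-\beta_j)^2$ and $\beta_j^2$, as in the quadratic scoring rule of Brier~\cite{Brier}. Since
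\[
\alpha(A-\beta)^2+(A-\alpha)\beta^2=A\bigl(\alpha(A-\alpha)+(\alpha-\beta)^2\bigr),
\]
dividing by $A$ yields
\[
\sum_{\omega\in\Omega_j}\bigl(\alpha_\omega(A-\alpha_\omega)+(\alpha_\omega-\beta_j)^2\bigr)\le\rho\,\beta_j(A-\beta_j)+Ae_j .
\]
Each letter occurs equally often in $\Enc(X)$ and in the other encoded words together. Hence $\rho\sum_{j\le BL}\beta_j(A-\beta_j)$ equals the sum of $\alpha_\omega(A-\alpha_\omega)$ over all rounds $\omega$. Summing over $j$, we obtain
\[
\sum_{j\le BL}\sum_{\omega\in\Omega_j}(\alpha_\omega-\beta_j)^2\le\sum_{\omega\notin\Omega}\alpha_\omega(A-\alpha_\omega)+A\sum_je_j\le4A^2\delta Q .
\]
Each round in $\Omega$ that is not free contributes at least $1$ to the left-hand side. Adding the rounds outside $\Omega$ proves the claim.
\end{proof}

\begin{lemma}\label{lem:no2}
There is an assignment with fewer than $\theta M$ false clauses.
\end{lemma}
\begin{proof}
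Call a round \emph{good} if it is aligned and not cut. By Lemmas~\ref{lem:push} and~\ref{lem:free2}, at most $(\eta+7A^2\delta)Q$ rounds are not good. Set a variable to true if some good round of its job starts while the clock is in $X_3$. Such a round descends from a positive clause, so all rounds of this job that descend from negative clauses start later. None of them starts while the clock is in $X_2$.

Let $C$ be a false clause, and consider the good rounds that descend from the letter $C$ in the words of its variables. If $C$ is positive, then all its variables are false, and these rounds start in the intervals of the $|C|-1$ copies of $C$ in $X_1$. If $C$ is negative, then all its variables are true, and these rounds start in the intervals of the $|C|-1$ copies of $C$ in $X_4$.

Let $e(C)$ be the sum of the values $e_j$ within these intervals. By~\eqref{eq:cap}, there are at most $(|C|-1)\rho B+2e(C)/A$ such rounds. The words of the variables contain $|C|\rho B$ rounds that descend from $C$. Thus at least $\rho B-2e(C)/A$ of them are not good.

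If at least $\theta M$ clauses were false, then at least $\theta M\rho B-2\delta Q\ge(\theta/5-2\delta)Q$ rounds would not be good. This would imply $\theta/5\le\eta+9A^2\delta$, contrary to the choice of $\eta$ and $\delta$.
\end{proof}

By Lemmas~\ref{lem:yes2} and~\ref{lem:no2}, the optimal makespan is $T$ if the formula is satisfiable, and it exceeds $(1+\delta)T$ otherwise. The instance has $2T=N^{O(\log^*N)}$ operations. Arguing as for Theorem~\ref{thm:main}, we obtain the following.

\begin{theorem}\label{thm:two}
There are constants $\delta,c>0$ such that $J2|pmtn|C_{\max}$, even with unit operations, has no $(1+\delta)$-approximation algorithm that runs in polynomial time, unless $\NP\subseteq\DTIME(n^{O(\log^*n)})$, and none that runs in time $O(2^{n^{c/\log^*n}})$, unless ETH fails.
\end{theorem}

\end{document}
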